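# Kudla's arithmetic modularity conjecture for orthogonal Shimura varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the generating series of arithmetic special cycles on the integral model of a GSpin Shimura variety over $\mathbb Q$, with values in the Gillet–Soulé arithmetic Chow group, is a nonholomorphic Siegel modular form. This holds in every dimension and codimension, includes all singular and indefinite Fourier coefficients, and holds over $\mathbb Z$ for every maximal lattice.

## 1. Introduction

Let $(V,Q)$ be a rational quadratic space of signature $(n,2)$ with $n\ge1$, and put $k=1+n/2$. Let $L\subset V$ be an even lattice, and let $\Sigma$ be a finite set of primes containing those at which $L$ is not maximal. Let $\mathcal M$ be the normal flat model over $\mathbb Z[\Sigma^{-1}]$ of the GSpin Shimura variety of $L$ [HM1].

Kudla [Ku2] asked for the modularity of generating series of special cycles in Chow groups and, ultimately, in arithmetic Chow groups, where heights are defined. The latter problem [Ku2, §5] concerns the *arithmetic theta series*
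$$\widehat\phi_d(\tau)=\sum_{T\in\mathrm{Sym}_d(\mathbb Q)}\ \sum_{\boldsymbol\mu\in(L^\vee/L)^d}\widehat{\mathcal Z}(T,\boldsymbol\mu;v)\,q^T\,\mathfrak e_{\boldsymbol\mu}.$$
Here $\tau\in\mathbb H_d$, $v=\operatorname{Im}\tau$, $q^T=e(\operatorname{tr}T\tau)$ and $e(x)=e^{2\pi ix}$. The coefficients, defined in §2, lie in the arithmetic Chow group $\widehat{\mathrm{CH}}{}^d(\mathcal M)$ with complex coefficients.

**Previous results.**

* Modularity in cohomology is due to Kudla and Millson [KM].
* In the Chow group of the generic fibre it was proved by Borcherds [Bo2] for $d=1$. Building on W. Zhang [Zh], it was proved by Bruinier [Br] and Raum [Ra1] for $d=2$, and by Bruinier and Raum [BR] for all $d$. Raum [Ra2] recently proved the unitary analogue.
* Howard and Madapusi [HM2] proved it in the ordinary Chow group $\mathrm{CH}^d(\mathcal M)$, under hypotheses on $\Sigma$ that make $\mathcal M$ regular.
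* In the arithmetic Chow group, the case $d=1$ is known [KRY, BBK, HM1]; see [ES] for the comparison of Green functions. The case $d=2$ is known for Shimura curves [KRY], through an arithmetic Siegel–Weil formula. See [BZ] for a survey of such formulas, which concern the top codimension.
* Garcia and Sankaran [GaS] constructed Green currents for all $d$. Sankaran [Sa] proved modularity of individual Fourier–Jacobi coefficients in the arithmetic Chow group of a compact generic fibre.

To my knowledge the arithmetic problem was open for general $d$, even on the generic fibre.

Let $a$ be the natural map from smooth $(d-1,d-1)$-forms on $\mathcal M(\mathbb C)$ to $\widehat{\mathrm{CH}}{}^d(\mathcal M)$. Give the target the finest locally convex topology for which $a$ is continuous. A linear functional $\lambda$ is then continuous exactly when $\lambda\circ a$ is continuous in the $C^\infty$ topology.

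**Theorem 1.1.** *Let $1\le d\le n+1$.*

*(a) For every continuous functional $\lambda$, the series $\lambda(\widehat\phi_d)$ converges absolutely and locally uniformly to a smooth function of moderate growth on $\mathbb H_d$. This function transforms under $\mathrm{Mp}_{2d}(\mathbb Z)$ with weight $k$ and the Weil representation of $L$.*

*(b) The series $\widehat\phi_d(\tau)$ itself converges in the Hausdorff quotient of $\widehat{\mathrm{CH}}{}^d(\mathcal M)$, and its sum satisfies the same transformation law. If $\mathcal M(\mathbb C)$ is compact, then $\widehat{\mathrm{CH}}{}^d(\mathcal M)$ is already Hausdorff.*

For example, suppose that $\mathcal M$ is regular and that $\mathcal Y\to\mathcal M$ is a morphism from a regular $d$-dimensional scheme, flat and projective over $\mathbb Z$. Then the heights $\widehat{\deg}\,\widehat{\mathcal Z}(T,\boldsymbol\mu;v)|_{\mathcal Y}$ are the Fourier coefficients of a Siegel modular form. Every functional on $\mathrm{CH}^d(\mathcal M)$ is continuous, so the theorem also extends [HM2] to singular models. As in [HM1, HM2], we work on $\mathcal M$ itself. We make no claim about toroidal compactifications.

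**Method.** We follow the plan of [Zh, Br]: first prove that the Fourier–Jacobi coefficients are modular, then prove convergence. Integrally, the usual argument for the first step fails, because special cycles have vertical components of excess dimension and are not models of Shimura varieties.

Our main new tool is Theorem 4.3, a modularity theorem for metrized line bundles on the components of a virtual special cycle. It needs no information about their geometry. We invert an auxiliary prime, add level structure there, and divide the restricted divisor series by a matrix of theta functions. A second auxiliary prime recovers the information lost at the first.

The division adapts an idea of [Br], and the primitives in §4.3 are in the spirit of [ES]. The splitting of Green currents in §3 extends ideas of [GaS, Sa]. The convergence proof in §6 is an inhomogeneous version of Pollack's method [Po]. The modularity theorems of [BR, HM2] are not used.

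## 2. The arithmetic special cycles

### 2.1. Green currents

Each component of $\mathcal M(\mathbb C)$ is an orbifold $\Gamma\backslash\mathcal D$, where $\mathcal D$ is a component of the space of isotropic lines $\mathbb Cz\subset V_{\mathbb C}$ with $(z,\bar z)<0$. It comes with a lattice in the genus of $L$ whose discriminant group is identified with $L^\vee/L$. We treat one component at a time, call this lattice $L$, and write currents as $\Gamma$-invariant currents on $\mathcal D$.

Metrize the tautological bundle $\omega$ by $\|z\|^2=|(z,\bar z)|/(4\pi e^{\gamma_E})$, where $\gamma_E$ is Euler's constant. Let $\Omega$ be the Chern form of $\widehat\omega^{-1}$, and put $dd^c=\frac{i}{2\pi}\partial\bar\partial$. A vector $x\in V_{\mathbb R}$ defines a section $s_x:z\mapsto(x,z)$ of $\omega^{-1}$. Following [Ku1], put
$$R(x)=\frac{2|(x,z)|^2}{|(z,\bar z)|},\qquad \xi(x)=\int_1^\infty e^{-2\pi tR(x)}\frac{dt}t,\qquad \varphi(x)=e^{-2\pi R(x)}(\Omega+i\theta_x\wedge\bar\theta_x).$$
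Here $\theta_x$ is $(2\pi e^{\gamma_E})^{-1/2}\nabla s_x$, written in a local unitary frame. For $x\neq0$ and $v>0$,
$$\xi(\sqrt v\,x)+\log\|s_x\|^2\ \text{ is smooth, and equals }-\log v\text{ where }s_x=0.\tag{2.1}$$

For a tuple $\mathbf x=(x_1,\dots,x_r)$, put $Q(\mathbf x)=\frac12((x_i,x_j))$ and $R(\mathbf x)=\sum R(x_i)$. Let $\mathcal D_{\mathbf x}$ be the common zero locus of the $s_{x_i}$, and $\delta_{\mathbf x}$ its current of integration. This locus is empty unless $\mathbf x$ spans a positive definite space. The forms
$$\varphi(\mathbf x)=\bigwedge_i\varphi(x_i),\qquad \eta(\mathbf x)=\sum_ie^{-2\pi R(x_i)}\bigwedge_{j\ne i}\varphi(x_j)$$
are $e^{-2\pi R(\mathbf x)}$ times polynomials in $\Omega$ and $\sum\theta_{x_i}\wedge\bar\theta_{x_i}$. They are therefore invariant under the right action of $\mathrm O(r)$ on $\mathbf x$.

If $\mathbf x$ is linearly independent, the $s_{x_i}$ vanish transversally, and by [GaS, §2]
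$$\xi(\mathbf x)=\int_1^\infty\eta(\sqrt t\,\mathbf x)\frac{dt}{t}\qquad\text{satisfies}\qquad dd^c\xi(\mathbf x)+\delta_{\mathbf x}=\varphi(\mathbf x).\tag{2.2}$$
For the empty tuple, $\xi=0$ and $\delta=\varphi=1$.

Now let $\mathbf x\in V^d$ have rank $r$, and let $v>0$ be a real $d\times d$ matrix. Write $\mathbf x=\mathbf eP$, where $\mathbf e$ is a basis of the group $\sum\mathbb Zx_i$, and put $v'=Pv\,{}^tP$. Define
$$\mathfrak g(\mathbf x,v)=\Omega^{d-r}\wedge\xi(\mathbf e\sqrt{v'})-\log\frac{\det v}{\det v'}\;\Omega^{d-r-1}\wedge\delta_{\mathbf x},\tag{2.3}$$
omitting the second term if $r=d$. This does not depend on $\mathbf e$. For $r=d$ it is the Green form $\xi(\mathbf x\sqrt v)$ of [GaS]. For $r<d$ it is normalized so that Kudla's product formula holds (Remark 5.3).

### 2.2. Integral models

We use the following facts from [HM1, §§6, 9]; see also [HM2, §2].

**(M1)** For connected $Y\to\mathcal M$ there is a positive definite rational quadratic space of special quasi-endomorphisms. It contains disjoint subsets $V_\mu(Y)$, for $\mu\in L^\vee/L$, which are compatible with addition and negation, and $Q(x)\equiv Q(\mu)\bmod\mathbb Z$ on $V_\mu(Y)$. At a complex point $z$ we have $V_\mu=\{x\in\mu+L:x\perp z\}$. The stack $\mathcal Z(T,\boldsymbol\mu)$ of tuples $\mathbf x\in\prod V_{\mu_i}$ with $Q(\mathbf x)=T$ is finite and unramified over $\mathcal M$.

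**(M2)** For $t>0$, the stack $\mathcal Z(t,\mu)$ is a *generalized Cartier divisor*: étale locally on $\mathcal M$ it is a disjoint union of effective Cartier divisors. In its first infinitesimal neighbourhood it is the zero locus of the obstruction to deforming $x$. This obstruction is a section of $\omega^{-1}$, equal to $s_x$ over $\mathbb C$ [HM1, §6.5]. Thus the normal bundle of $\mathcal Z(t,\mu)$ is isomorphic to $\omega^{-1}$, by an isomorphism that equals $ds_x$ over $\mathbb C$.

**(M3)** Let $N>1$ be a power of a prime $p$. The model $\mathcal M_1$ for $NL$ and $\Sigma\cup\{p\}$ is a finite étale cover of $\mathcal M[1/p]$, compatibly with $\widehat\omega$ and with special quasi-endomorphisms. Only the condition on $p$-adic realizations changes. So on connected $\mathcal M_1$-schemes, $V_\mu=\bigsqcup_{\mu_1\subset\mu+L}V_{\mu_1}$ and $N^{-1}V_\mu\subset\bigcup_{\mu_1}V_{\mu_1}$, where $\mu_1\in N^{-1}L^\vee/NL$.

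Let $\widehat{\mathrm{Pic}}$ denote the group of hermitian line bundles, written additively. Let $a(f)$ be the trivial bundle with $-\log\|1\|^2=f$. For $t\in\mathbb Q$, let $\widehat{\mathcal Z}(t,\mu;v)\in\widehat{\mathrm{Pic}}(\mathcal M)$ be the divisor $\mathcal Z(t,\mu)$, or the zero divisor if $t\le0$, with Green function $\sum\xi(\sqrt v\,y)$. The sum is over $0\ne y\in\mu+L$ with $Q(y)=t$. If $(t,\mu)=(0,0)$, add $\widehat\omega^{-1}-a(\log v)$.

Let $\rho_L$ be the Weil representation of $\mathrm{Mp}_2(\mathbb Z)$. The Siegel theta function
$$\vartheta_L=v\sum_{y\in L^\vee}q^{Q(y)}e^{-2\pi vR(y)}\mathfrak e_y$$
has weight $k-2$ and type $\rho_L$. Let $\mathcal F_1$ be the part $v\le1$ of the standard fundamental domain, where $\tau=u+iv$.

**(M4)** If $f=\sum c(t,\mu)q^t\mathfrak e_\mu^\vee$ is weakly holomorphic of weight $2-k$ and type $\rho_L^\vee$, with integral coefficients, then in $\widehat{\mathrm{Pic}}(\mathcal M)\otimes\mathbb Q$
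$$\sum_{t,\mu}c(-t,\mu)\,\widehat{\mathcal Z}(t,\mu;1)+a\Big(\int_{\mathcal F_1}\langle f,\vartheta_L\rangle\frac{du\,dv}{v^2}\Big)=0.\tag{2.4}$$

The terms with $t<0$ are summed as functions. This is [HM1, Theorem A], which says that $c(0,0)\widehat\omega$ is represented by $\sum_{t>0}c(-t,\mu)\mathcal Z(t,\mu)$ with the regularized theta lift [Bo1] as Green function. Cutting the fundamental domain at $v=1$ writes that lift as the integral in (2.4) plus $\sum_{y\ne0}c(-Q(y),y)\xi(y)$.

### 2.3. The classes

We use intersection theory on Deligne–Mumford stacks: refined Gysin maps, their commutativity, and Segre classes. See [Fu, Chapters 2, 6, 20], [Vi], and, over general bases, [Kh]. Finite pushforwards to $\mathcal M$ are usually omitted from the notation. An integral stack is *horizontal* if it is flat over $\mathbb Z$, and *vertical* otherwise.

Let $\widehat{\mathrm{CH}}{}^d_{\rm cur}$ be the space of pairs $(Z,G)$, where $Z$ is a complex cycle of codimension $d$ on $\mathcal M$ and $G$ is any $(d-1,d-1)$-current. Pairs are taken modulo the complex span of the $(\operatorname{div}f,-\log|f|^2\delta_W)$, for rational functions $f$ on integral substacks $W$, and of the $(0,\partial G_1+\bar\partial G_2)$. Put $a(G)=(0,G)$.

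The group $\widehat{\mathrm{CH}}{}^d(\mathcal M)$ is the subspace on which the *curvature* $dd^cG+\delta_Z$ is smooth [GS1, GS2, Gi]. We do not impose invariance under complex conjugation, which would only cut out a direct summand. The first arithmetic Chern class of $\widehat\omega^{-1}$ acts by
$$\widehat c\,([W],G)=(\operatorname{div}s,\,-\log\|s\|^2\delta_W+\Omega\wedge G),$$
where $s$ is a nonzero rational section of $\omega^{-1}|_W$.

For $T>0$ of size $r$, the stack $\mathcal Z=\mathcal Z(T,\boldsymbol\mu)$ is open and closed in the fibre product of the divisors $\mathcal Z(t_{ii},\mu_i)$. Let $[\mathcal Z]^{\rm vir}\in\mathrm{CH}_{n+1-r}(\mathcal Z)_{\mathbb Q}$ be the part on $\mathcal Z$ of their refined intersection. By (M2) and [Fu, Proposition 6.1],
$$[\mathcal Z]^{\rm vir}=\{c(\omega^{-1})^r\cap s(\mathcal Z,\mathcal M)\}_{n+1-r}.$$
So this class is unchanged by a change of basis in $\mathrm{GL}_r(\mathbb Z)$. The generic fibre of $\mathcal Z$ is smooth of dimension $n-r$, or empty. Hence rational equivalences between representatives of $[\mathcal Z]^{\rm vir}$ are vertical, and $([\mathcal Z]^{\rm vir},0)\in\widehat{\mathrm{CH}}{}^r_{\rm cur}$ is well defined.

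If $(T,\boldsymbol\mu)$ is $\mathrm{GL}_d(\mathbb Z)$-equivalent to $(\operatorname{diag}(T',0),(\boldsymbol\mu',0))$ with $T'>0$ of size $r\ge0$, put
$$\mathcal C(T,\boldsymbol\mu)=\widehat c^{\,d-r}([\mathcal Z(T',\boldsymbol\mu')]^{\rm vir},0).$$
Otherwise $\mathcal Z(T,\boldsymbol\mu)$ is empty, and we put $\mathcal C(T,\boldsymbol\mu)=0$. Finally, define
$$\widehat{\mathcal Z}(T,\boldsymbol\mu;v)=\mathcal C(T,\boldsymbol\mu)+a\Big(\sum_{\mathbf x\in\boldsymbol\mu+L^d,\ Q(\mathbf x)=T}\mathfrak g(\mathbf x,v)\Big).\tag{2.5}$$
The sum converges by (3.1) below. By (2.2) the curvature is the Kudla–Millson form $\sum\varphi(\mathbf x\sqrt v)$, so the class lies in $\widehat{\mathrm{CH}}{}^d(\mathcal M)$. In the setting of [HM2], its image in $\mathrm{CH}^d(\mathcal M)$ is the corrected class defined there. For $\gamma\in\mathrm{GL}_d(\mathbb Z)$, the definitions give
$$\widehat{\mathcal Z}({}^t\gamma T\gamma,\boldsymbol\mu\gamma;v)=\widehat{\mathcal Z}(T,\boldsymbol\mu;\gamma v\,{}^t\gamma).\tag{2.6}$$

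## 3. Splitting the Green currents

Fix a Euclidean norm on $V_{\mathbb R}$ and a compact set $K\subset\mathcal D$. Write $\|G\|_K$ for the mass of a current on $K$. Constants may depend on $K$, and $C$ may change from line to line.

The form $Q+R$ is positive definite at each point of $\mathcal D$. So there is $c_K>0$ such that, on $K$,
$$e^{-2\pi R(\mathbf x)}\le\varepsilon(\mathbf x):=\exp\big(2\pi\operatorname{tr}Q(\mathbf x)-c_K|\mathbf x|^2\big).$$
For an independent $r$-tuple $\mathbf e$, let $\sigma$ be the least singular value of $\mathbf e:\mathbb R^r\to V_{\mathbb R}$, and put $B(\mathbf e)=1+|\mathbf e|+\sigma^{-1}$.

**Lemma 3.1.** *(i) We have $\|\delta_{\mathbf e}\|_K\ll\varepsilon(\mathbf e)$, and $\|\xi(\sqrt t\,\mathbf e)\|_K\ll t^{-1}B(\mathbf e)^C\varepsilon(\mathbf e)$ for $t\ge1$.*

*(ii) If $Q(\mathbf e)>0$ and $y$ has nonzero component $y^\perp$ orthogonal to $\mathbf e$, then $\|\xi(y)\delta_{\mathbf e}\|_K\ll(1+|y^\perp|^{-2})\,\varepsilon(y,\mathbf e)$.*

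*Proof.* Euclidean orthonormal frames form a compact family, and their sections vanish transversally. Hence, uniformly for orthonormal $\mathbf e$ or $(y,\mathbf e)$ and for $u\ge0$,
$$\operatorname{vol}(K\cap\mathcal D_{\mathbf e})\ll1,\qquad\int_Ke^{-uR(\mathbf e)}\ll(1+u)^{-r},\qquad\int_{K\cap\mathcal D_{\mathbf e}}e^{-uR(y)}\ll(1+u)^{-1}.$$
If $\mathcal D_{\mathbf e}$ meets $K$ then $\varepsilon(\mathbf e)\ge1$, which gives the first bound.

In general $R(\mathbf e)\ge\sigma^2R(\mathbf e_0)$, where $\mathbf e_0$ is an orthonormal frame with the same span. So for $u\ge1$,
$$\int_Ke^{-2\pi uR(\mathbf e)}\ll\varepsilon(\mathbf e)(1+(u-1)\sigma^2)^{-r}\ll\varepsilon(\mathbf e)B(\mathbf e)^{2r}u^{-r}.$$
Also $|\eta(\sqrt u\,\mathbf e)|\ll(uB(\mathbf e)^2)^{r-1}e^{-2\pi uR(\mathbf e)}$. Integrating against $du/u$ over $u\ge t$ proves (i).

For (ii), on $\mathcal D_{\mathbf e}$ the function $R(y)$ depends only on $y$ modulo the span of $\mathbf e$. At a point of $K\cap\mathcal D_{\mathbf e}$, the vector $y^\perp$ is orthogonal to $\mathbf e$ for $Q+R$. Its Euclidean distance from the span is therefore $\gg|y^\perp|$. Now argue as before, using the third estimate. ∎

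In (2.3), the singular values of $\mathbf e\sqrt{v'}$ are the nonzero singular values of $\mathbf x\sqrt v$. For $\mathbf x\in(L^\vee)^d$, the product of the nonzero singular values of $\mathbf x$ is $|\wedge^r\mathbf x|\gg1$. Thus $B(\mathbf e\sqrt{v'})$ and $(\det v')^{\pm1}$ are polynomially bounded in $|\mathbf x|+|v|+|v^{-1}|$. Since $|q^{Q(\mathbf x)}|\,\varepsilon(\mathbf x\sqrt v)=e^{-c_K|\mathbf x\sqrt v|^2}$, we obtain
$$\sum_{\mathbf x\in(L^\vee)^d}\|\mathfrak g(\mathbf x,v)\|_K\,|q^{Q(\mathbf x)}|\ll(|v|+|v^{-1}|)^C.\tag{3.1}$$

Write $\equiv$ for equality of currents modulo $\operatorname{im}\partial+\operatorname{im}\bar\partial$. Part (a) of the next lemma is the star product formula of [GaS]. We need its degenerate form and bounds for the primitives.

**Lemma 3.2.** *Let $\mathbf e$ be an independent $r$-tuple and $y\in V_{\mathbb R}$.*

*(a) If $y$ is not in the span of $\mathbf e$, then $\xi(y,\mathbf e)\equiv\xi(y)\delta_{\mathbf e}+\varphi(y)\wedge\xi(\mathbf e)$.*

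*(b) If $y=\mathbf ec$ with $c\in\mathbb R^r$, then $\Omega\wedge\xi(\mathbf e\sqrt{1+c\,{}^tc})\equiv\varphi(y)\wedge\xi(\mathbf e)-\log(1+|c|^2)\,\delta_{\mathbf e}$.*

*In each case the difference is $\partial\bar\partial G_0+\partial G_1+\bar\partial G_2$, where the $G_i$ depend equivariantly on $y$ and the orbit $\mathbf e\,\mathrm O(r)$, and $\|G_i\|_K\ll(|y|+B(\mathbf e))^C\varepsilon(y,\mathbf e)$.*

*Proof.* The case $r=0$ is trivial. Put $f_t=e^{-2\pi tR(y)}$ and $\xi_t=\xi(\sqrt t\,\mathbf e)$. By (2.2),
$$\eta(\sqrt t(y,\mathbf e))=f_t(\delta_{\mathbf e}+dd^c\xi_t)-\varphi(\sqrt t\,y)\wedge t\partial_t\xi_t,\qquad t\partial_t\varphi(\sqrt t\,y)=-dd^cf_t.$$
Integration by parts in $t$ gives
$$\begin{aligned}\int_1^X\big(\eta(\sqrt t(y,\mathbf e))-f_t\delta_{\mathbf e}\big)\frac{dt}t={}&\varphi(y)\wedge\xi(\mathbf e)-\varphi(\sqrt Xy)\wedge\xi_X\\&+\int_1^X(f_t\,dd^c\xi_t-dd^cf_t\wedge\xi_t)\frac{dt}t.\end{aligned}\tag{3.2}$$
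We have
$$f\,\partial\bar\partial\xi-\partial\bar\partial f\wedge\xi=\partial\bar\partial(f\xi)-\partial(\bar\partial f\wedge\xi)+\bar\partial(\partial f\wedge\xi),$$
and $|f_t|+|df_t|\ll t^{1/2}(1+|y|)^2\varepsilon(y)$. By Lemma 3.1(i), the last integral in (3.2) converges as $X\to\infty$ to an exact current of the stated form.

It remains to find the limit of $\varphi(\sqrt Xy)\wedge\xi_X$. In case (a), use $s_y$ and the $s_{e_i}$ as coordinates near their common zeros. The mass there is $O(X\cdot X^{-1}\int_X^\infty t^{-2}dt)$, and away from these zeros it decays exponentially. So the limit is $0$, which proves (a).

In case (b), rotate $\mathbf e$ so that $y=|c|e_1$, and rescale the coordinates normal to $\mathcal D_{\mathbf e}$ by $\sqrt X$. A test form then tends to its restriction to $\mathcal D_{\mathbf e}$, which has top degree. By dominated convergence the limit is $\delta_{\mathbf e}$ times an integral over a normal fibre $\mathbb C^r$. On that fibre, with $u_i=2\pi R(e_i)$ and the angles integrated out, $\varphi(\sqrt t\,e_i)$ becomes $te^{-tu_i}du_i$. The fibre integral is therefore
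$$\int_1^\infty\int_0^\infty|c|^2e^{-(|c|^2+t)u}\,du\,\frac{dt}t=\log(1+|c|^2).$$
Finally, $f_t\delta_{\mathbf e}=\delta_{\mathbf e}$, and $(y,\mathbf e)$ is $\mathrm O(r+1)$-equivalent to $(0,\mathbf e\sqrt{1+c\,{}^tc})$. These two tuples give the same left side in (3.2). Comparing the right sides proves (b). ∎

Put $g=d-1$. Write $d$-tuples as $(y,\mathbf x)$, write $\boldsymbol\mu=(\mu,\nu)$, and put
$$T=\begin{pmatrix}t&*\\ *&S\end{pmatrix},\qquad v=\begin{pmatrix}v_1&v_1{}^t\alpha\\v_1\alpha&w+v_1\alpha\,{}^t\alpha\end{pmatrix},\qquad\tilde y=\sqrt{v_1}\,(y+\mathbf x\alpha).$$
If $y$ is not in the span of $\mathbf x$, put $\xi^*(y,\mathbf x;v_1)=\xi(\sqrt{v_1}\,y)$. Otherwise put $\xi^*(y,\mathbf x;v_1)=-\log(v_1/N^2)$, where $N$ is the order of $y$ modulo $\sum\mathbb Zx_i$. Define
$$\mathcal E(T,\boldsymbol\mu;v_1)=\mathcal C(T,\boldsymbol\mu)+a\Big(\sum\xi^*(y,\mathbf x;v_1)\,\Omega^{g-\operatorname{rk}\mathbf x}\wedge\delta_{\mathbf x}\Big).$$
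Here and in the next statement, the sum is over $(y,\mathbf x)\in\boldsymbol\mu+L^d$ with $Q(y,\mathbf x)=T$.

**Proposition 3.3.** $\ \widehat{\mathcal Z}(T,\boldsymbol\mu;v)=\mathcal E(T,\boldsymbol\mu;v_1)+a\big(\sum\varphi(\tilde y)\wedge\mathfrak g(\mathbf x,w)\big)$.

*Proof.* Let $\mathbf x=\mathbf eP$ have rank $r$, as in (2.3), and put $w'=Pw\,{}^tP$. We claim that
$$\mathfrak g((y,\mathbf x),v)\equiv\xi^*(y,\mathbf x;v_1)\,\Omega^{g-r}\wedge\delta_{\mathbf x}+\varphi(\tilde y)\wedge\mathfrak g(\mathbf x,w).\tag{3.3}$$
Note that $\det v=v_1\det w$. Let $v'$ be the matrix in (2.3) for the tuple $(y,\mathbf x)$.

Suppose that $y$ is not in the span of $\mathbf x$. The argument of $\xi$ in (2.3) is then orthogonally equivalent to $(\tilde y,\mathbf e\sqrt{w'})$, and $\det v'=v_1\det w'$. Apply Lemma 3.2(a), together with
$$\xi(\tilde y)\delta_{\mathbf x}=\xi(\sqrt{v_1}\,y)\delta_{\mathbf x},\qquad\delta_{(y,\mathbf x)}=\varphi(\tilde y)\wedge\delta_{\mathbf x}-dd^c(\xi(\tilde y)\delta_{\mathbf x}).$$

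Suppose instead that $\tilde y=\mathbf e\sqrt{w'}\,c$. The argument of $\xi$ is then orthogonally equivalent to $\mathbf e\sqrt{w'}\sqrt{1+c\,{}^tc}$, and $\det v'=N^2(1+|c|^2)\det w'$. Apply Lemma 3.2(b) and $\varphi(\tilde y)\wedge\delta_{\mathbf x}=\Omega\wedge\delta_{\mathbf x}$. The terms $\log(1+|c|^2)$ cancel, and (3.3) follows.

For fixed $T$, the factor $\varepsilon((y,\mathbf x)\sqrt v)$ is a constant times a Gaussian. By Lemmas 3.1 and 3.2, all the primitives can therefore be summed, and their sums are $\Gamma$-invariant. ∎

## 4. Metrized line bundles on a special cycle

In this section $\tau=u+iv\in\mathbb H_1$. Fix $S>0$ of size $g$, with $0\le g\le n$, and fix $\nu$ with $\mathcal Z(S,\nu)\neq\emptyset$. Put $\kappa=k-g/2$ and $S[b]={}^tbSb$.

### 4.1. Theta decomposition

By (M1), the lattice
$$L^\sharp=\{(y,l)\in V\oplus\mathbb Z^g:y\in\nu l+L\}$$
is even for the form $Q(y)-S[l]$. Its discriminant group $A$ consists of the pairs $(\mu,b)\in L^\vee/L\times\mathbb Q^g$ with $2Sb\equiv(\nu,\mu)\bmod\mathbb Z^g$, modulo $(\mu,b)\sim(\mu+\nu l,b+l)$. Its order is $|L^\vee/L|\det(2S)$.

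We view vectors in $\mathbb C[A]$ as functions on $V\oplus\mathbb Q^g$ supported on the dual lattice. For a sublattice of finite index, the inclusion of such functions and its adjoint, the trace, intertwine the Weil representations.

Define $\Theta(\tau,\zeta):\mathbb C[A]\to\mathbb C[L^\vee/L]$ by
$$\Theta(\tau,\zeta)H=\sum_{\mu,b}H(\mu,b)\,e(S[b]\tau+2\,{}^tbS\zeta)\,\mathfrak e_\mu.$$
This is the inclusion for a sublattice $L\oplus M\mathbb Z^g\subset L^\sharp$, followed by contraction with the Jacobi theta series of $(M\mathbb Z^g,S)$. So it is a Jacobi form of weight $g/2$, index $S$ and type $\operatorname{Hom}(\rho_A,\rho_L)$. By uniqueness of Fourier expansions in $\zeta$, for every $\tau$ and every prime $p$,
$$\bigcap_{\beta\in\mathbb Z[1/p]^g}\ker\Theta(\tau,\beta)=0.\tag{4.1}$$

### 4.2. The line bundles

Let $W$ be a normal integral stack of finite type with a map to $\mathcal Z(S,\nu)$ that is étale on generic fibres. We allow $W$ to be vertical. Let $\mathbf x$ be the universal tuple on $W$, so that $W(\mathbb C)$ is locally $\mathcal D_{\mathbf x}$.

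Let $U=U(m,\mu,b)\to W$ classify the $y\in V_\mu$ such that $y-\mathbf xb\perp\mathbf x$ and $Q(y-\mathbf xb)=m$. It is open and closed in $\mathcal Z(m+S[b],\mu)\times_{\mathcal M}W$. Étale locally, each branch of $U$ is cut out by one equation. Since $W$ is normal, this equation is either zero or a nonzerodivisor. Hence
$$U=U^{\rm div}\sqcup U^{\rm et},$$
where $U^{\rm div}$ is a generalized Cartier divisor on $W$ and $U^{\rm et}\to W$ is finite étale.

At a complex point, let $I(m,\mu,b)$ be the set of $y\in\mu+L$ satisfying the same two conditions. Define in $\widehat{\mathrm{Pic}}(W)$
$$\mathcal L_W(m,\mu,b;v)=\Big(U^{\rm div},\sum_{y\in I(m,\mu,b),\ y\ne\mathbf xb}\xi(\sqrt v\,y)\Big)+\deg(U^{\rm et}/W)\big(\widehat\omega^{-1}-a(\log v)\big).$$
The substitution $y\mapsto y+\mathbf xl$ shows that this depends only on the class of $(\mu,b)$ in $A$. Moreover,
$$\widehat{\mathcal Z}(t,\mu;v)|_W=\sum_b\mathcal L_W(t-S[b],\mu,b;v),\tag{4.2}$$
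where the terms with $S[b]>t$ are summed as functions. For $t\le0$ this is the definition. For $t>0$, the branches of $\mathcal Z(t,\mu)$ containing $W$ contribute the norm of their normal bundle. By (M2) and (2.1), each such branch contributes $\widehat\omega^{-1}-a(\log v)$.

### 4.3. Removing the dependence on $v$

On $\mathbb H_1\times W(\mathbb C)$ put
$$\vartheta=v\sum_{m}\sum_{(\mu,b)\in A}\ \sum_{y\in I(m,\mu,b)}e^{-2\pi vR(y)}q^m\mathfrak e_{(\mu,b)}.$$
Then $\Theta(\tau,\zeta)\vartheta$ is $\vartheta_L$ with the factor $e((y,\mathbf x\zeta))$ inserted. By Poisson summation this transforms as a Jacobi form of weight $k-2$. By (4.1), $\vartheta$ has weight $\kappa-2$ and type $\rho_A$.

Define $F_0=\sum F_0(m,\mu,b;v)q^m\mathfrak e_{(\mu,b)}$ by
$$F_0(m,\mu,b;v)=\sum_{y\in I(m,\mu,b)}\int_v^{t_m}e^{-2\pi tR(y)}\frac{dt}t,\qquad t_m=\begin{cases}1&m\ge0,\\ \infty&m<0.\end{cases}$$
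The series converges to a smooth function, because $Q+R$ is positive definite and $R(y)\ge-2m$. It satisfies $\partial_{\bar\tau}F_0=-\frac i{2v^2}\vartheta$.

A *primitive* is a smooth function $F$ on $\mathbb H_1\times W(\mathbb C)$, of weight $\kappa$ and type $\rho_A$, such that $F-F_0=\sum_{m\ge-C}e_mq^m$ for some $C$. Here the components of the $e_m$ are required to be real smooth functions on $W(\mathbb C)$.

**Lemma 4.1.** *Primitives exist. Two primitives differ by a finite sum $\sum f_iu_i$, where the $f_i$ are weakly holomorphic forms with rational coefficients and the $u_i$ are real smooth functions on $W(\mathbb C)$.*

*Proof.* Let $\chi(v)$ be smooth, equal to $0$ for $v\le2$ and to $1$ for $v\ge3$. On the modular orbifold, $-\frac i{2v^2}\vartheta\,d\bar\tau-\bar\partial(\chi F_0)$ has compact support.

Forms with a pole of order at most $C$ at the cusp are the sections of a vector bundle on the compactified orbifold, and its $H^1$ vanishes for large $C$. Hodge theory then gives a continuous linear right inverse to $\bar\partial$. Apply it to the form above and add $\chi F_0$. The result $F$ is smooth in both variables, and $F-F_0$ is holomorphic in $\tau$ with pole order at most $C$.

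Replacing $F$ by $\frac12(F(\tau)+\overline{F(-\bar\tau)})$ makes the coefficients real. This preserves modularity, since the two standard generators act in $\rho_A$ by symmetric unitary matrices.

The last assertion follows, after multiplication by $\Delta^C$, from McGraw's theorem that modular forms for a Weil representation have a basis with integral coefficients [McG]. ∎

For a primitive $F$, with Fourier coefficients $F(m,\mu,b;v)$, put
$$h_W=\sum_m\sum_{(\mu,b)\in A}\big(\mathcal L_W(m,\mu,b;v)-a(F(m,\mu,b;v))\big)\,q^m\mathfrak e_{(\mu,b)}.$$
The difference $\mathcal L_W-a(F_0)$ equals $\mathcal L_W(m,\mu,b;1)$ for $m\ge0$ and vanishes for $m<0$. So $h_W$ is a formal Laurent series that does not depend on $v$.

### 4.4. Modularity

**Lemma 4.2.** *For distinct primes $p,p'$, the kernel of $\widehat{\mathrm{Pic}}(W)\to\widehat{\mathrm{Pic}}(W[1/p])\oplus\widehat{\mathrm{Pic}}(W[1/p'])$ is torsion.*

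*Proof.* This is trivial for vertical $W$. Let $W$ be horizontal, and let $s,s'$ be trivializations of norm $1$ over $W[1/p]$ and $W[1/p']$. The unit $f=s/s'$ has absolute value $1$ on $W(\mathbb C)$, so it is locally constant there. Thus $E=\mathbb Q(f)$ is a number field, and $f\mapsto f^{-1}$ induces complex conjugation in every embedding of $E$. By normality, $\mathcal O_E\subset\mathcal O(W)$.

Let $\mathfrak a$ be the part of the fractional ideal $(f)$ above $p$. Then $\bar{\mathfrak a}=\mathfrak a^{-1}$. Write $\mathfrak a^j=(x)$ with $j\ge1$, and put $f_p=x/\bar x$. This element generates $\mathfrak a^{2j}$ and has absolute value $1$ in every embedding. So $f_p$ is a unit on $W[1/p]$, and $f^{2j}/f_p$ is a unit on $W[1/p']$. The sections $s^{2j}/f_p$ and $s'^{\,2j}f^{2j}/f_p$ glue to a global trivialization of norm $1$. ∎

**Theorem 4.3.** *For every additive map $\lambda:\widehat{\mathrm{Pic}}(W)\to\mathbb C$, the series $\lambda(h_W)$ is a weakly holomorphic modular form of weight $\kappa$ and type $\rho_A$.*

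*Proof.* By Lemma 4.2, $\lambda$ is a sum of two additive maps that factor through $W[1/p]$ and $W[1/p']$. So assume that $\lambda$ factors through $\widehat{\mathrm{Pic}}(W[1/p])$. Fix $\tau_*\in\mathbb H_1$. It suffices to show that $\lambda(h_W)$ is the expansion of a meromorphic modular form that is holomorphic at $\tau_*$.

*Step 1: adding level.* By (4.1), there are finitely many $\beta_i\in\mathbb Z[1/p]^g$ such that the maps $\Theta(\tau_*,\beta_i)$ have no common kernel. Choose a power $N>1$ of $p$ with all $l_i=N\beta_i$ integral. Let $W_1$ be a connected component of $W\times_{\mathcal M}\mathcal M_1$, with $\mathcal M_1$ as in (M3). The norm map shows that $\widehat{\mathrm{Pic}}(W[1/p])\to\widehat{\mathrm{Pic}}(W_1)$ has torsion kernel, so $\lambda$ extends to $\widehat{\mathrm{Pic}}(W_1)$.

By (M3), the tuple $\mathbf x/N$ has a well-defined coset $\nu_1\in(N^{-1}L^\vee/NL)^g$ on $W_1$. Apply §§4.1–4.3 to $(NL,S/N^2,\nu_1,W_1)$. This gives $L_1^\sharp$, $A_1$, $\Theta_1(\tau)=\Theta_1(\tau,0)$, a primitive $F_1$, and a series $h_1$.

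We continue to write the projection of $y$ to the span of $\mathbf x$ as $\mathbf xb$. In this coordinate $L_1^\sharp$ and $L^\sharp$ lie in the same quadratic space, and pairs $(\mu_1,b)\in A_1$ satisfy
$$2Sb/N\equiv(\nu_1,\mu_1)\bmod\mathbb Z^g.\tag{4.3}$$
Define $J:\mathbb C[A_1]\to\mathbb C[A]$ by $(JH)(\mu,b)=\sum_{\mu_1\subset\mu+L}H(\mu_1,b)$. This is the inclusion followed by the trace for $L_1^\sharp\supset L_1^\sharp\cap L^\sharp\subset L^\sharp$, so it is an intertwiner.

By (M3), $J$ carries the line bundles for $NL$ to the pullbacks of the $\mathcal L_W$. Also $JF_1$ is a primitive for $L$ on $W_1$. Since $\lambda\circ a$ is $\mathbb Q$-linear, Lemma 4.1 shows that $\lambda(h_W)-J\lambda(h_1)$ is a weakly holomorphic modular form. It remains to treat $J\lambda(h_1)$.

*Step 2: the series $\phi=\Theta_1\lambda(h_1)$ is modular.* Put $G=\Theta_1F_1$. It has weight $k$ and satisfies $\partial_{\bar\tau}G=-\frac i{2v^2}\vartheta_{NL}$. By (4.2), the coefficients of $\phi$ are
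$$\lambda\big(\widehat{\mathcal Z}(t,\mu_1;1)|_{W_1}-a(G(t,\mu_1;1))\big).$$
They are even in $\mu_1$. For $f$ as in (M4) for the lattice $NL$, Stokes' theorem applied to $\langle f,G\rangle d\tau$ gives
$$\int_{\mathcal F_1}\langle f,\vartheta_{NL}\rangle\frac{du\,dv}{v^2}=-\sum_{t,\mu_1}c(-t,\mu_1)\,G(t,\mu_1;1).$$
Comparing with (2.4), we see that $\langle f,\phi\rangle$ has constant term zero. Such $f$ span all weakly holomorphic forms of their weight and type [McG]. By Serre duality [Bo2, Theorem 3.1], applied to $\Delta^C\phi$, the series $\phi$ is weakly holomorphic of weight $k$ and type $\rho_{NL}$.

*Step 3: division.* By (4.3), $e(2\,{}^tbS\beta_i)=e((\nu_1l_i,\mu_1))$. Hence
$$(\Theta(\tau,\beta_i)JH)(\mu)=\sum_{\mu_1\subset\mu+L}e((\nu_1l_i,\mu_1))\,(\Theta_1(\tau)H)(\mu_1).$$
Let $\mathcal K\subset\mathbb C((q^{1/M}))$ be the field of meromorphic functions on the disc $|q^{1/M}|<1$, with $M$ sufficiently divisible. By the choice of the $\beta_i$ and Cramer's rule, there is a matrix $\Xi$ over $\mathcal K$, holomorphic at $\tau_*$, with $J=\Xi\Theta_1$. Therefore $J\lambda(h_1)=\Xi\phi$ has entries in $\mathcal K$ and is holomorphic at $\tau_*$.

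The linear system $\Theta_1H=\phi$ has a solution over $\mathbb C((q^{1/M}))$, so it has a solution $H$ over $\mathcal K$. For $\gamma\in\mathrm{Mp}_2(\mathbb Z)$, the transform $H|_\kappa\gamma$ is another meromorphic solution on $\mathbb H_1$. Thus
$$(JH)|_\kappa\gamma=J(H|_\kappa\gamma)=\Xi\phi=JH.$$
So $J\lambda(h_1)=JH$ is modular. ∎

## 5. The Fourier–Jacobi coefficients

Keep $S>0$ and $d=g+1$, and put
$$T_{m,b}=\begin{pmatrix}m+S[b]&{}^tbS\\Sb&S\end{pmatrix},\qquad\text{so that }\det T_{m,b}=m\det S.$$
Represent $[\mathcal Z(S,\nu)]^{\rm vir}$ by $\sum n_W[W]$, where each $W$ is the normalization of an integral closed substack. The horizontal $W$ correspond to the components of the generic fibre and have $n_W=1$. Pushing forward $(\operatorname{div}s,-\log\|s\|^2)$ defines a map $\pi_{W*}:\widehat{\mathrm{Pic}}(W)\to\widehat{\mathrm{CH}}{}^d_{\rm cur}$.

**Proposition 5.1.** $\ \sum_Wn_W\,\pi_{W*}\mathcal L_W(m,\mu,b;v)=\mathcal E(T_{m,b},(\mu,\nu);v)$.

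*Proof.* If $m+S[b]>0$, then by (M2) the part on $U$ of the refined intersection of $[W]$ with $\mathcal Z(m+S[b],\mu)$ is
$$U\cdot[W]=[U^{\rm div}]+c_1(\omega^{-1})\cap[U^{\rm et}].$$
For vertical $W$ we thus have $\pi_{W*}\mathcal L_W=(U\cdot[W],0)$. In particular, the left side of the proposition does not depend on the representative of the virtual class. This is also clear when $m+S[b]\le0$.

If $m<0$, then $U$ is empty and both sides are given by the same current. If $m>0$, then $U^{\rm et}$ is empty for horizontal $W$, and $\sum n_W\,U\cdot[W]$ is by definition the virtual class of $\mathcal Z(T_{m,b},(\mu,\nu))$. The currents again agree.

Let $m=0$. Then $\mathcal Z'=\mathcal Z(T_{0,b},(\mu,\nu))$ is the closed substack of $\mathcal Z=\mathcal Z(S,\nu)$ on which $\mathbf xb\in V_\mu$. If it is empty we argue as for $m<0$, so assume that it is not. Let $N$ be the order of $b$ modulo $\mathbb Z^g$. Cancel the terms $\xi(\sqrt v\,y)$ and $-\log v$ from both sides. What remains to be proved is
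$$\Psi\Big(\sum n_W[W]\Big)=\widehat c\,([\mathcal Z']^{\rm vir},0)+a(\log N^2\cdot\delta_{\mathcal Z'}).\tag{5.1}$$
Here $\Psi[W]=\widehat c\,([W],0)$ if $W$ maps into $\mathcal Z'$, and $\Psi[W]=([\mathcal Z'\times_{\mathcal Z}W],0)$ otherwise. If $N=1$, then $\mathcal Z'=\mathcal Z$ and (5.1) is trivial.

Let $N>1$. By the elementary divisor theorem, we may change bases so that $\mathcal Z'$ classifies tuples $(e,\mathbf x')$ and $\mathcal Z'\to\mathcal Z$ is given by $(e,\mathbf x')\mapsto(Ne,\mathbf x')$. On cycles with no horizontal component in $\mathcal Z'$, the map $\Psi$ is the part on $\mathcal Z'$ of the refined intersection with the divisor of $e$, equipped with the zero current.

Let $Y$ run over the normalized components of a virtual cycle for $\mathbf x'$. Let $D'\subset D$ be the pullbacks of $\mathcal Z'\subset\mathcal Z$ to $Y$. The virtual classes of $\mathcal Z'$ and $\mathcal Z$ are the same linear combination of the $D'\cdot[Y]$ and the $D\cdot[Y]$, respectively. So it suffices to prove
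$$\Psi(D\cdot[Y])=\widehat c\,(D'\cdot[Y],0)+a(\log N^2\cdot\delta_{D'}).\tag{5.2}$$

If $Y$ is vertical, commutativity of Gysin maps turns the left side into the first Chern class of the normal bundle of the divisor of $Ne$, capped with $D'\cdot[Y]$. By (M2), this is (5.2).

If $Y$ is horizontal, then $D$ and $D'$ are generalized Cartier divisors on $Y$. Branch by branch, write $D=D'+D''$. The generic fibres of $D'$ and $D''$ are disjoint inside the smooth stack $D_{\mathbb Q}$. We have $\Psi[D']=\widehat c\,([D'],0)$. By commutativity on the vertical stack $D'\times_DD''$,
$$\Psi[D'']=(D'\cdot[D''],0)=(D''\cdot[D'],0).$$
The restriction of $D''$ to $D'$ is the pseudo-divisor given by the natural map of normal bundles $\mathcal N_{D'}\to\mathcal N_D|_{D'}$. By (M2) both bundles are $\omega^{-1}$, and on the generic fibre the map is multiplication by $N$, because $ds_{Ne}=N\,ds_e$.

Vertical components of $D'$ therefore contribute zero. A horizontal component $X$ contributes $(\operatorname{div}(N|_X),0)=a(\log N^2\cdot\delta_X)$. This proves (5.2). ∎

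Call a linear functional $\lambda$ on $\widehat{\mathrm{CH}}{}^d_{\rm cur}$ *smooth* if $\lambda(a(G))=\int G\wedge\psi$ for some smooth compactly supported form $\psi$. If $\lambda$ is smooth, so is $\lambda\circ\widehat c$.

**Corollary 5.2.** *For smooth $\lambda$, the series*
$$H_{S,\nu}(\tau)=\sum_m\sum_{(\mu,b)\in A}\lambda\big(\mathcal E(T_{m,b},(\mu,\nu);v)\big)\,q^m\mathfrak e_{(\mu,b)}$$
*converges absolutely and has weight $\kappa$ and type $\rho_A$.*

*Proof.* Choose a primitive $F_W$ for each $W$. By Proposition 5.1,
$$H_{S,\nu}=\sum_Wn_W\Big((\lambda\circ\pi_{W*})(h_W)+\int_{W(\mathbb C)}F_W\,\psi\Big).$$
The first term is modular by Theorem 4.3. The second is a smooth modular form by construction. ∎

**Remark 5.3.** Take $\alpha=0$ in Proposition 3.3, sum over the off-diagonal block of $T$, and use Proposition 5.1 and (4.2). This gives Kudla's product formula $\widehat\phi_d(\operatorname{diag}(\tau_1,\tau_0))=\widehat\phi_1(\tau_1)\cdot\widehat\phi_{d-1}(\tau_0)$, coefficient by coefficient.

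## 6. Polynomial growth

The next lemma is an inhomogeneous Sturm bound. Its constants do not depend on the representation.

**Lemma 6.1.** *Given $\kappa,C_0\ge0$, there are $C_1>0$ and an integer $m_0\ge2$ with the following property. Let $H=H^++H^-$ have weight $\kappa$ for a finite-dimensional unitary representation of $\mathrm{Mp}_2(\mathbb Z)$. Suppose that $H^+=\sum_{m\ge0}c(m)q^m$ is holomorphic on $\mathbb H_1$, with exponents of bounded denominator, and that $\|H^-(\tau)\|\le B(v+v^{-1})^{C_0}$. Then for $m>m_0$,*
$$\|c(m)\|\le C_1m^{\kappa+C_0}B',\qquad\text{where }B'=B+\sum_{m'\le m_0}\|c(m')\|.$$

*Proof.* Put $v_*=\sqrt3/2$, and choose $m_0$ with $2^\kappa e^{-2\pi m_0(v_*-1/2)}\le\frac12$. Let $H^>=\sum_{m>m_0}c(m)q^m$ and $M(v)=\max_u\|H^>(u+iv)\|$. Then $\|H-H^>\|\le B'(v+v^{-1})^{C_0}$. The maximum principle for $q^{-m_0}H^>$ gives
$$M(v')\le e^{-2\pi m_0(v'-v)}M(v)\qquad(v'\ge v).\tag{6.1}$$
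A point $\tau$ with $v\le\frac12$ is equivalent to a point $\tau'$ with $v_*\le v'\le1/v$, and $\|H(\tau)\|=(v'/v)^{\kappa/2}\|H(\tau')\|$. Hence
$$M(v)\le v^{-\kappa}\big(M(v_*)+2B'(2/v)^{C_0}\big)\qquad(v\le\tfrac12).\tag{6.2}$$
At $v=\frac12$, (6.1) and (6.2) give $M(\frac12)\le\frac12M(\frac12)+O(B')$. So $M(v_*)\ll B'$, and (6.2) gives $M(v)\ll B'v^{-\kappa-C_0}$. Finally, $\|c(m)\|\le e^{2\pi}M(1/m)$. ∎

**Proposition 6.2.** *For smooth $\lambda$, we have $|\lambda(\mathcal C(T,\boldsymbol\mu))|\ll(1+\operatorname{tr}T)^C$ for all $T\ge0$.*

*Proof.* Only matrices with bounded denominators occur. We show by induction on $d$, for all smooth $\lambda$, that
$$\mathfrak m(X)=1+\max\{|\lambda(\mathcal C(T,\boldsymbol\mu))|:T>0,\ \det T\le X\}$$
grows polynomially. The maximum is finite by reduction theory, and the case $d=0$ is trivial. This claim suffices. Indeed, a matrix $T\ge0$ of rank $r$ is equivalent to $\operatorname{diag}(T',0)$ with $\det T'\le(\operatorname{tr}T)^r$, and we can apply the claim to $\lambda\circ\widehat c^{\,d-r}$.

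Let $T>0$ with $\det T\le X$, where $X\ge2$. We may assume that $T$ is Minkowski reduced, with its largest diagonal entry placed first. The product of the diagonal entries is $\asymp\det T$, and each is $\gg1$. Writing $T=T_{m,b}$, we get
$$\det S\ll X^{1-1/d},\qquad\operatorname{tr}S\ll X,\qquad m\ll X.$$
We may assume that $\mathcal Z(S,\nu)\ne\emptyset$. Split $H_{S,\nu}=H^++H^-$ according to the two terms in the definition of $\mathcal E$. The coefficients of $H^+$ are the numbers $\lambda(\mathcal C(T_{m',b'},(\mu',\nu)))$.

To bound $H^-$, lift $\psi$ to a form supported in a compact set $K\subset\mathcal D$. A tuple $\mathbf x$ with $Q(\mathbf x)=S$ and $\mathcal D_{\mathbf x}\cap K\neq\emptyset$ has $|\mathbf x|^2\ll\operatorname{tr}S$. So there are $O(X^C)$ such tuples. There is an integer $M\ll\det S$ such that every $b'$ has denominator dividing $M$ and every $y-\mathbf xb'$ lies in $M^{-1}L$. By Lemma 3.1(ii), each $\mathbf x$ contributes to each component of $H^-$ at most a constant times
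$$|\log v|+\log M+\sum_{0\ne y\in M^{-1}L}(1+M^2/v)\,e^{-c_Kv|y|^2}.$$
Since $|A|\ll X$, we obtain $\|H^-\|\ll X^C(v+v^{-1})^{C_0}$, with $C$ and $C_0$ independent of $S$. In particular $H^+$ converges, and Lemma 6.1 applies.

The series $H^+$ has $O(X)$ scalar coefficients with $m'\le m_0$. Those with $m'>0$ belong to matrices of determinant at most $m_0\det S$. Those with $m'=0$ are zero or are values of $\lambda\circ\widehat c$ on classes of size $d-1$ and determinant at most $\det S$. They are $O(X^C)$ by induction. Thus
$$\mathfrak m(X)\ll X^C\,\mathfrak m(CX^{1-1/d}).$$
Put $\theta=1-\frac1{2d}$. For $X$ larger than some $X_0>1$, we get $\mathfrak m(X)\le X^{C}\mathfrak m(X^\theta)$. Iteration gives $\mathfrak m(X)\le X^{C/(1-\theta)}\mathfrak m(X_0)$. ∎

## 7. Proof of Theorem 1.1

**Convergence for smooth $\lambda$.** By (2.5), (3.1) and Proposition 6.2, the series $\lambda(\widehat\phi_d)$ converges absolutely and locally uniformly, and its sum is $O((|v|+|v^{-1}|)^C)$.

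For smoothness, iterate (3.3). This replaces $\mathfrak g(\mathbf x,v)$ by a sum of products of factors $\varphi$, a power of $\Omega$, and one factor $\xi^*\delta$. By Lemma 3.1, each $v$-derivative of such a product has mass at most a polynomial in $|\mathbf x|$ times $\varepsilon(\mathbf x\sqrt v)$, locally uniformly in $v$. So the series can be differentiated termwise.

**Modularity for smooth $\lambda$.** The group $\mathrm{Mp}_{2d}(\mathbb Z)$ is generated by the following elements, which act in the Weil representation as indicated.

* The translations $\tau\mapsto\tau+B$ multiply $\mathfrak e_{\boldsymbol\mu}$ by $e(\operatorname{tr}Q(\boldsymbol\mu)B)$.
* The maps $\tau\mapsto\gamma\tau\,{}^t\gamma$, for $\gamma\in\mathrm{SL}_d(\mathbb Z)$, send $\mathfrak e_{\boldsymbol\mu}$ to $\mathfrak e_{\boldsymbol\mu\gamma^{-1}}$.
* The copy of $\mathrm{Mp}_2(\mathbb Z)$ in the first coordinate acts by $\rho_L\otimes1$.

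These elements generate because the full inversion is a product of conjugates of the inversion in the first coordinate. The first transformation law follows from (M1), and the second from (2.6).

For the third, write $\tau=\left(\begin{smallmatrix}\tau_1&{}^t\zeta\\\zeta&\tau_0\end{smallmatrix}\right)$ and $\zeta=\alpha\tau_1+\beta$ with $\alpha,\beta$ real. By absolute convergence it suffices to treat the subseries with fixed $(S,\nu)$. Proposition 3.3 splits this subseries into two parts.

The second part is obtained by applying $\lambda\circ a$ to
$$\sum_{\mathbf x}\mathfrak g(\mathbf x,w)\wedge\sum_{y\in L^\vee}\varphi(\tilde y)\,q^{Q(y,\mathbf x)}\mathfrak e_y,$$
which converges absolutely by Lemma 3.1. The inner sum equals
$$e\big(\operatorname{tr}S(\tau_0-\zeta\,{}^t\alpha)\big)\sum_y\varphi\big(\sqrt{v_1}(y+\mathbf x\alpha)\big)\,e\big(Q(y+\mathbf x\alpha)\tau_1+(y+\tfrac12\mathbf x\alpha,\mathbf x\beta)\big)\mathfrak e_y.$$
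The matrix $\tau_0-\zeta\,{}^t\alpha$ and its imaginary part $w$ are invariant under $\mathrm{Mp}_2(\mathbb Z)$. The last sum is the Kudla–Millson theta series with characteristics $(\mathbf x\alpha,\mathbf x\beta)$. It has weight $k$ and type $\rho_L$, by Poisson summation and [KM].

The first part is formed from the classes $\mathcal E$. It vanishes unless $\mathcal Z(S,\nu)\neq\emptyset$. If $S>0$, it equals
$$e(\operatorname{tr}S\tau_0)\,\Theta(\tau_1,\zeta)\,H_{S,\nu}(\tau_1),$$
which has weight $k$ and type $\rho_L$ by Corollary 5.2.

If $S$ has rank $r<g$, we use the action of $\mathrm{SL}_g(\mathbb Z)$, which commutes with $\mathrm{Mp}_2(\mathbb Z)$, to arrange that $S=\operatorname{diag}(S',0)$ and $\nu=(\nu',0)$. Then $\mathcal E(T,\boldsymbol\mu;v_1)$ vanishes unless $T=\operatorname{diag}(T',0)$ with $T'$ of size $r+1$. In that case it equals $\widehat c^{\,g-r}\mathcal E(T',(\mu,\nu');v_1)$. So the previous case applies to $S'$ and $\lambda\circ\widehat c^{\,g-r}$.

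**General continuous $\lambda$.** The functional $\lambda\circ a$ is a compactly supported current of type $(n+1-d,n+1-d)$, killed by $\partial$ and $\bar\partial$. The Bott–Chern complexes of smooth forms and of currents are quasi-isomorphic complexes of fine sheaves [De, VI.12], so they have the same compactly supported cohomology. Hence
$$\lambda\circ a=\psi+dd^cG,$$
where $\psi$ is smooth and closed, and both $\psi$ and $G$ have compact support. On orbifolds one passes to a finite cover and averages. For $d=n+1$ the current is locally constant, and we take $G=0$.

Let $\lambda''$ pair the curvature of a class with $G$. Part (a) holds for $\lambda''$ by [KM]. The functional $\lambda'=\lambda-\lambda''$ satisfies $\lambda'\circ a=\psi$. It extends to a smooth functional on $\widehat{\mathrm{CH}}{}^d_{\rm cur}$ by
$$\lambda'(Z,G')=\lambda'(Z,G_Z)+\int(G'-G_Z)\wedge\psi,$$
where $G_Z$ is any Green current for $Z$. This is well defined, because two Green currents differ by a smooth form modulo $\operatorname{im}\partial+\operatorname{im}\bar\partial$ [GS1, §1.2]. This proves (a).

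**Part (b).** A functional on $\mathrm{CH}^d(\mathcal M)$ yields, by (a), a holomorphic Siegel modular form of fixed weight and type. Such forms make up a finite-dimensional space. So the images of the coefficients span a finite-dimensional subspace of $\mathrm{CH}^d(\mathcal M)$.

The preimage of this subspace in $\widehat{\mathrm{CH}}{}^d(\mathcal M)$ is the sum of a finite-dimensional space and a quotient of the space of smooth forms. Its Hausdorff quotient is therefore a nuclear Fréchet space. In such a space weakly Cauchy sequences converge and continuous functionals separate points. Thus (a) gives both convergence and the transformation law.

Finally, let $\mathcal M(\mathbb C)$ be compact. The kernel of $a$ lies between $\operatorname{im}\partial+\operatorname{im}\bar\partial$ and $\ker dd^c$. By Hodge theory, the former is closed and has finite codimension in the latter. So $\ker a$ is closed, and $\widehat{\mathrm{CH}}{}^d(\mathcal M)$ is Hausdorff. ∎
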